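\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On commensurated subgroups of isotropic $S$-arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Margulis and Zimmer on commensurated subgroups for all isotropic simple groups over number fields. The conjecture was known for such groups when the group of integral points itself has higher rank. We settle the remaining cases, which include $\SL_2(\Z[1/p])$. The method carries over to totally disconnected targets a technique from the theory of abstract homomorphisms: the closures of the unipotent subgroups are parametrized by a ring, and this parametrization is used to control the whole group.
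\end{abstract}

\maketitle

\section{Introduction}\label{S-Intro}

This paper determines the commensurated subgroups of the non-uniform higher rank $S$-arithmetic groups over number fields. Theorem \ref{T-Main} below shows that they are the ones predicted by a conjecture that Margulis and Zimmer made in the late 1970s (see \cite[\S1]{SW}).

Let $k$ be a number field with ring of integers $\cO$, and let $V_\infty$ be its set of archimedean places. Let $G$ be an absolutely almost simple simply connected $k$-group. For a set of places $S\supset V_\infty$, a subgroup of $G(k)$ is \emph{$S$-arithmetic} if it is commensurable with $G(\cO_S)$, and we put $\rk_S G=\sum_{v\in S}\rk_{k_v}G$. A group $\Gamma$ \emph{commensurates} $\Lambda$ if $\gamma\Lambda\gamma^{-1}$ is commensurable with $\Lambda$ for all $\gamma\in\Gamma$. The conjecture reads as follows.

\medskip
\noindent (MZ) \ \parbox[t]{0.88\textwidth}{Suppose that $\rk_S G\ge 2$, and let $\Gamma\subset G(k)$ be $S$-arithmetic. Then every subgroup of $\Gamma$ commensurated by $\Gamma$ is either finite or $S'$-arithmetic for some $V_\infty\subset S'\subset S$.}
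\medskip

\begin{remark}
For finite $S$, the lattice $G(\cO_S)\subset\prod_{v\in S}G(k_v)$ is non-uniform exactly when $G$ is $k$-isotropic. This is the case we treat. We prove nothing about anisotropic groups, or about the analogue of (MZ) over function fields.
\end{remark}

Venkataramana \cite{V87} proved (MZ) for $G(\Z)$ when $G$ has $\Q$-rank at least two. Shalom and Willis \cite{SW} introduced the structure theory of totally disconnected groups into the problem. They proved (MZ) for all split groups except $\SL_2$ over $\Q$ and over imaginary quadratic fields. Recently, Shalom, Venkataramana and Willis \cite{SVW} proved it for isotropic groups under the assumption $\rk_{V_\infty}G\ge 2$, that is, when $G(\cO)$ is already a higher rank lattice.

These results leave out the isotropic groups with $\rk_{V_\infty}G=1$. Examples are $\SL_2(\Z[1/p])$, $\SL_2(\Q)$, and the $S$-arithmetic groups over Bianchi groups and over the non-uniform arithmetic lattices in $\mathrm{Spin}(n,1)$ and $\mathrm{SU}(n,1)$. Here $G(\cO)$ has many infinite normal subgroups of infinite index, so no argument inside $G(\cO)$ can succeed. One has to exclude thin subgroups of $G(\cO)$ that are commensurated by $G(\cO_S)$. This is an instance of the Greenberg--Shalom question on discrete groups with dense commensurator, whose relation to (MZ) is discussed in \cite{BFML}. That question was answered for normal subgroups of lattices by Fisher, Mj and van Limbeek \cite{FML}, following Koberda and Mj \cite{KM}.

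Our main result covers all isotropic groups, and does not require the commensurated subgroup to lie in $\Gamma$.

\begin{theorem}\label{T-Main}
Let $G$ be an absolutely almost simple simply connected isotropic group over a number field $k$. Let $S\supset V_\infty$ be a set of places, possibly infinite, with $\rk_SG\ge2$, and let $\Gamma\subset G(k)$ be $S$-arithmetic. Then every infinite subgroup $\Lambda\subset G(k)$ commensurated by $\Gamma$ is $S'$-arithmetic for some $S'\supset V_\infty$. If $\Lambda\subset\Gamma$, then $S'\subset S$. In particular, {\rm (MZ)} holds for $G$.
\end{theorem}

Thus an infinite commensurated subgroup of $\SL_2(\Z[1/p])$ either has finite index or is commensurable with $\SL_2(\Z)$. We record two consequences. The first describes abstract homomorphisms to totally disconnected groups. The second extends the result of \cite{FML}, for the lattices in question, from normal subgroups to commensurated ones.

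\begin{corollary}\label{C-Hom}
Keep the notation of Theorem \ref{T-Main}, with $S$ finite. Let $\rho\colon\Gamma\to H$ be a homomorphism with dense image into a non-discrete totally disconnected locally compact group. Then there are a subset $T\subset S\setminus V_\infty$ and a continuous surjective homomorphism
\[
\theta\colon H\to G_T/Z(G_T),\qquad G_T=\prod_{v\in T}G(k_v),
\]
with compact kernel, such that $\theta\circ\rho$ is the natural map.
\end{corollary}

\begin{corollary}\label{C-GS}
Let $G$ be as in Theorem \ref{T-Main}, and suppose that $k$ has only one archimedean place $\infty$. Let $\Gamma_0\subset G(k)$ be commensurable with $G(\cO)$, and let $\Lambda\subset\Gamma_0$ be an infinite subgroup of infinite index that is commensurated by $\Gamma_0$. Then the commensurator of $\Lambda$ in $G(k_\infty)$ is discrete.
\end{corollary}

The plan of the proof comes from the work of Rapinchuk and Ruiter \cite{RR} on abstract representations, which builds on \cite{IR} (see also \cite{KS}). There one takes the Zariski closures of the images of the root subgroups, recognizes in them an algebraic ring, extends the root maps to this ring, and is left with a central kernel. We do the same with a locally compact completion $H$ of $\Gamma$ in place of the linear target. In the essential case $S=V_\infty\cup\{v\}$, we first show that the closures in $H$ of the unipotent subgroups are parametrized by the ring $A=k_v\times\prod_{w\notin S}\cO_w$. This starts from the observation of \cite{SW} that integral unipotent subgroups normalize compact open subgroups.

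We then study the kernel $C$ of the natural map $H\to G(k_v)$. The extended unipotent maps let us separate off the $k_v$-part of a commutation identity, of the kind Serre \cite{Serre} used in the congruence subgroup problem for $\SL_2$. It follows that an element $t$ of a split torus has only bounded orbits on $C$. From this we deduce that $C$ is central up to a compact subgroup and a finite index, and finally that $C$ is compact.

In \S\ref{S-Prelim} we collect the results we use on arithmetic groups and on totally disconnected groups. The unipotent subgroups and the ring $A$ are treated in \S\ref{S-Ring}. In \S\ref{S-Kernel} we analyze $C$ and prove the statements above.

\medskip
\noindent{\sc Notations and conventions:} From now on $G$ is as in Theorem \ref{T-Main}, with a fixed $k$-embedding $G\subset\SL_N$. For a $k$-subgroup $X$ of a special linear group, $X(\cO_S)$ and $X(\cO_v)$ are the groups of points with entries in these rings. For an integer $m\ge1$, the congruence subgroups of level $m$ are $X(m\cO_S)$ and $X(m\cO_v)$. \emph{Arithmetic} means $V_\infty$-arithmetic, and $\A_f$ is the ring of finite adeles of $k$. We abbreviate ``totally disconnected locally compact'' to \emph{t.d.l.c.}

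\section{Arithmetic groups and totally disconnected groups}\label{S-Prelim}

\subsection{Arithmetic groups}
Fix opposite minimal parabolic $k$-subgroups $P^\pm$ of $G$, with unipotent radicals $U^\pm$ and common Levi subgroup $L$. Fix also a $k$-cocharacter $\chi\colon\mathbb G_m\to Z(L)$ whose weights are positive on $\operatorname{Lie}U^+$ and negative on $\operatorname{Lie}U^-$. The product map $U^-\times L\times U^+\to G$ is an open immersion defined over $k$. Its image is the \emph{big cell}.

For finite $S$, the $S$-arithmetic subgroups of $G(k)$ are finitely generated and Zariski-dense \cite{PR}. We need three deeper facts about them.

\begin{theorem}\label{T-Global}
Let $S$ be finite with $\rk_SG\ge2$, and let $\Gamma\subset G(k)$ be $S$-arithmetic.
\begin{enumerate}
\item {\rm (Margulis \cite[Ch.~VIII]{Mar})} Every normal subgroup of $\Gamma$ is central in $G$ or has finite index. In particular, $\Gamma$ has finite abelianization.
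\item {\rm (Raghunathan \cite{Rag}, Venkataramana \cite{V94}; Vaserstein \cite{Vas} for $\SL_2$)} Let $U$ and $U'$ be the unipotent radicals of two opposite minimal parabolic $k$-subgroups. For every $m\ge1$, the groups $U(m\cO_S)$ and $U'(m\cO_S)$ generate a subgroup of finite index in $G(\cO_S)$.
\item {\rm (Lubotzky--Mozes--Raghunathan \cite{LMR})} If $u\in\Gamma$ is unipotent, then the word length of $u^n$ in $\Gamma$ is $O(\log|n|)$ as $|n|\to\infty$.
\end{enumerate}
\end{theorem}

The next statement lists standard properties of the local and adelic groups.

\begin{theorem}\label{T-Local}\
\begin{enumerate}
\item {\rm (Strong approximation \cite[Ch.~7]{PR})} $G(k)$ is dense in $G(\A_f)$, and $U^\pm(k)$ is dense in $U^\pm(\A_f)$.
\item {\rm (\cite[\S7.2]{PR}, \cite{Pra})} For a finite place $v$, the group $G(k_v)$ is noncompact, its proper normal subgroups are central, and its proper open subgroups are compact.
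\item {\rm (\cite[\S3.9]{Tits})} For almost all $v$, the group $G(\cO_v)$ is a maximal compact subgroup of $G(k_v)$.
\item {\rm (\cite{CW}, \cite[Ch.~X]{BoW})} For a finite place $v$, the continuous cohomology group $H^2_c(G(k_v),\R)$ with trivial coefficients vanishes.
\end{enumerate}
\end{theorem}

We will repeatedly clear denominators in the following way.

\begin{lemma}\label{L-Poly}
Let $S\supset V_\infty$ be a set of places.
\begin{enumerate}
\item Let $X$ and $Y$ be $k$-subgroups of special linear groups, and let $\varphi\colon X\to Y$ be a $k$-morphism of varieties with $\varphi(1)=1$. For every $m$ there is $m'$ with $\varphi(X(m'\cO_S))\subset Y(m\cO_S)$.
\item If $U$ is a unipotent $k$-subgroup of $G$, then every subgroup of finite index in $U(\cO_S)$ contains some $U(m\cO_S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries of $\varphi(x)-1$ are polynomials over $k$ in the entries of $x-1$, with no constant term. This gives (1). A subgroup of finite index contains all $d$-th powers for some $d$, so (2) follows from (1) applied to $u\mapsto\exp(d^{-1}\log u)$.
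\end{proof}

Part (1) applies to $\mathbb G_m$, viewed as the diagonal torus of $\SL_2$. It also shows that $G(k)$ commensurates $G(\cO_S)$, and that $P^\pm(k)$ commensurates $U^\pm(\cO)$.

\begin{lemma}\label{L-Normalized}
Let $S$ be finite with $\rk_SG\ge2$. Let $F\subset G(k)$ be a Zariski-dense subgroup normalized by a subgroup of finite index in $U^+(\cO_S)$. Then $F$ contains an $S$-arithmetic subgroup.
\end{lemma}

\begin{proof}
By Zariski density, there is $g\in F$ such that $gP^+g^{-1}$ is opposite to $P^+$. Put $U'=gU^+g^{-1}$. By Lemma \ref{L-Poly}, the normalizer of $F$ contains $U^+(m\cO_S)$ and $U'(m\cO_S)$ for some $m$. By Theorem \ref{T-Global}(2), it contains an $S$-arithmetic group $\Gamma_1$.

The group $F\cap\Gamma_1$ is normal in $\Gamma_1$. It contains $g\gamma g^{-1}\gamma^{-1}$ for every $\gamma$ in the Zariski-dense group $\Gamma_1\cap g^{-1}\Gamma_1g$. If all these commutators were central, then the morphism $x\mapsto gxg^{-1}x^{-1}$ would map the connected group $G$ into its finite center, and so would be trivial. This is impossible because $g$ is not central. Hence $F\cap\Gamma_1$ has finite index in $\Gamma_1$ by Theorem \ref{T-Global}(1).
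\end{proof}

The next lemma is a form of a known result of Venkataramana (cf.\ \cite{LZ}). We include a proof, since $G(\cO)$ may have noncongruence subgroups.

\begin{lemma}\label{L-Over}
Suppose that a subgroup $\Lambda\subset G(k)$ contains an arithmetic subgroup. Let $T$ be the set of finite places $v$ for which $\Lambda$ is unbounded in $G(k_v)$. Then $\Lambda$ is $(V_\infty\cup T)$-arithmetic.
\end{lemma}

\begin{proof}
By strong approximation, the closure $\Omega$ of $\Lambda$ in $G(\A_f)$ is open. Choose a compact open subgroup $\Omega_0\subset\Omega$. Then $\Omega=\Lambda\Omega_0$, so $G(k)\cap\Omega=\Lambda\cdot(G(k)\cap\Omega_0)$. The group $G(k)\cap\Omega_0$ is arithmetic, so it meets $\Lambda$ in a subgroup of finite index. Hence $\Lambda$ has finite index in $G(k)\cap\Omega$.

Let $\Omega_v$ be the projection of $\Omega$ to $G(k_v)$. It is an open subgroup. If $v\in T$, then $\Omega_v=G(k_v)$ by Theorem \ref{T-Local}(2). In that case $\Omega\cap G(k_v)$ is an open normal subgroup of $G(k_v)$, so $\Omega\supset G(k_v)$. If $v\notin T$, then $\Omega_v$ is compact, and for almost all such $v$ it equals $G(\cO_v)$ by Theorem \ref{T-Local}(3). Thus $\Omega$ is the direct product of the adelic group of $G$ over $T$ and a compact open subgroup of the adelic group over the remaining finite places. Therefore $G(k)\cap\Omega$ is $(V_\infty\cup T)$-arithmetic.
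\end{proof}

\subsection{Totally disconnected groups}
Let $\Delta$ be a countable group that commensurates a subgroup $\Lambda\subset\Delta$. The closure of the image of $\Delta$ in the symmetric group of $\Delta/\Lambda$ is a second countable t.d.l.c.\ group. The stabilizer of the trivial coset is a compact open subgroup whose preimage in $\Delta$ is $\Lambda$ (see \cite[\S3]{SW}). We call this group the \emph{completion} of $\Delta$ along $\Lambda$. The preimage in $\Delta$ of any of its compact open subgroups is commensurable with $\Lambda$.

Let $H$ be a t.d.l.c.\ group. For a compact open subgroup $W$ and an automorphism $\alpha$ of $H$, put
\[
\ell_W(\alpha)=\log\,[W:W\cap\alpha(W)].
\]
For any compact open subgroups we have $[W:W\cap W'']\le[W:W\cap W']\,[W':W'\cap W'']$. It follows that $\ell_W(\alpha\beta)\le\ell_W(\alpha)+\ell_W(\beta)$, and that $\ell_W-\ell_{W'}$ is a bounded function of $\alpha$. Elements of $H$ act on $H$ by conjugation.

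\begin{theorem}\label{T-Willis}
Let $\alpha$ be an automorphism of a t.d.l.c.\ group $H$.
\begin{enumerate}
\item {\rm (Willis \cite{Wil}; see \cite[\S2]{SW})} There is a compact open subgroup $W$ with $\ell_W(\alpha^{\pm n})=n\,\ell_W(\alpha^{\pm1})$ for all $n\ge0$.
\item {\rm (Willis \cite[Proposition 3]{Wil}; see \cite[\S3]{BaW})} The elements $h\in H$ for which $\{\alpha^n(h):n\in\Z\}$ is relatively compact form a closed subgroup.
\item {\rm (Schlichting \cite{Sch}, Bergman--Lenstra \cite{BL})} If $\ell_W$ is bounded on a subgroup $E\subset H$, then $E$ normalizes a subgroup commensurable with $W$.
\end{enumerate}
\end{theorem}

In (3), the closure of the normalized subgroup is compact and open, and it is again normalized by $E$.

\begin{lemma}\label{L-Stable}
An automorphism $\alpha$ of a t.d.l.c.\ group $H$ stabilizes a compact open subgroup in each of the following cases:
\begin{enumerate}
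\item $\ell_W(\alpha^n)=o(|n|)$ for some compact open subgroup $W$;
\item $H$ is second countable and every orbit of $\langle\alpha\rangle$ in $H$ is relatively compact.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The hypothesis does not depend on $W$. For $W$ as in Theorem \ref{T-Willis}(1), it gives $\ell_W(\alpha)=\ell_W(\alpha^{-1})=0$, that is, $\alpha(W)=W$.

(2) Write $H$ as an increasing union of compact open sets $X_i$. The closed sets $\bigcap_{n\in\Z}\alpha^{-n}(X_i)$ cover $H$. By Baire's theorem, one of them contains a coset of a compact open subgroup $W$. Then $\alpha^n(W)\subset X_i^{-1}X_i$ for all $n$. This compact set meets only finitely many cosets of $W$, so the numbers $[\alpha^n(W):\alpha^n(W)\cap W]=\exp\ell_W(\alpha^{-n})$ are bounded. Now apply (1).
\end{proof}

The following statement is essentially contained in \cite{SW}.

\begin{lemma}\label{L-Unip}
Let $\Gamma$ be as in Theorem \ref{T-Global}, and let $\rho\colon\Gamma\to H$ be a homomorphism to a t.d.l.c.\ group. Then $\rho(\Gamma\cap U^+(\cO))$ normalizes a compact open subgroup of $H$.
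\end{lemma}

\begin{proof}
Fix a compact open subgroup $W$. The group $E=\Gamma\cap U^+(\cO)$ is finitely generated and nilpotent, so $E=\langle e_1\rangle\cdots\langle e_r\rangle$ for suitable $e_i\in E$. By subadditivity and Theorem \ref{T-Global}(3), we have $\ell_W(\rho(e_i)^n)=O(\log|n|)$. By Lemma \ref{L-Stable}(1), $\rho(e_i)$ normalizes some compact open subgroup, so $\ell_W$ is bounded on $\rho(\langle e_i\rangle)$. Hence it is bounded on $\rho(E)$, and Theorem \ref{T-Willis}(3) applies.
\end{proof}

\section{The ring $A$ and the extension of the unipotent subgroups}\label{S-Ring}

In this section, $S$ is finite with $\rk_SG\ge2$, the group $\Gamma$ has finite index in $G(\cO_S)$, and $\Lambda\subset G(k)$ is an infinite subgroup commensurated by $\Gamma$.

The identity component of the Zariski closure of $\Lambda$ depends only on the commensurability class of $\Lambda$. It is therefore normalized by $\Gamma$, and hence by $G$. Since it is nontrivial, $\Lambda$ is Zariski-dense.

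Let $\Delta$ be the commensurator of $\Lambda$ in $G(k)$, and let $\rho$ be the map from $\Delta$ to its completion along $\Lambda$. Put $E=\Gamma\cap U^+(\cO)$. By Lemma \ref{L-Unip}, $\rho(E)$ normalizes a compact open subgroup. Its preimage $\Lambda_1\subset\Delta$ is commensurable with $\Lambda$ and normalized by $E$.

This already settles the case $S=V_\infty$, which for $\Lambda\subset\Gamma$ is due to \cite{SVW}.

\begin{proposition}\label{P-Arch}
If $S=V_\infty$, then $\Lambda$ contains an arithmetic subgroup.
\end{proposition}

\begin{proof}
Apply Lemma \ref{L-Normalized} to $\Lambda_1$.
\end{proof}

\emph{From here through Theorem \ref{T-Compact}, we assume that $S=V_\infty\cup\{v\}$ for a finite place $v$.} Let $\varepsilon\in\cO$ generate a positive power of the prime ideal of $v$. Then $\varepsilon\in\cO_S^\times$ and $|\varepsilon|_v<1$. The rings $\cO_S/m\cO_S$ are finite, so by Lemma \ref{L-Poly}(1) we may replace $\varepsilon$ by a power and assume that
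\[
t=\chi(\varepsilon)\in\Gamma .
\]
The element $t$ commutes with $L$. For $u\in U^\pm(k_v)$, we have $t^{n}ut^{-n}\to1$ in $G(k_v)$ as $n\to\pm\infty$.

When $\rk_{V_\infty}G=1$, Lemma \ref{L-Normalized} does not apply to $\Lambda_1$. We apply it instead to a larger group, which has more symmetry.

\begin{proposition}\label{P-Unip}
The group $\Lambda$ contains subgroups of finite index in $U^+(\cO)$ and in $U^-(\cO)$.
\end{proposition}

\begin{proof}
By symmetry, it is enough to treat $U^+$. For a subgroup $E'\subset\Gamma$, put
\[
F(E')=\bigl\{g\in\Delta:\ \{\rho(ege^{-1}):e\in E'\}\text{ is relatively compact}\bigr\}.
\]
This is a subgroup of $\Delta$. It does not change when $E'$ is replaced by a subgroup of finite index, and $\gamma F(E')\gamma^{-1}=F(\gamma E'\gamma^{-1})$ for $\gamma\in\Gamma$. Since $\Gamma\cap U^+(\cO_S)$ commensurates $E$, it normalizes $F(E)$. Moreover, $F(E)$ contains $\Lambda_1$, so it is Zariski-dense. By Lemma \ref{L-Normalized}, $F(E)$ contains an $S$-arithmetic subgroup. In particular, it contains $s=t^j$ for some $j\ge1$.

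Consider the morphism
\[
\varphi\colon U^+\to U^+,\qquad \varphi(u)=usu^{-1}s^{-1}.
\]
Since $s\in F(E)$, the set $\rho(\varphi(E))$ is relatively compact. The eigenvalues of the semisimple element $s$ on $\operatorname{Lie}U^+$ are positive powers of $\varepsilon$, so none equals $1$. Hence $\varphi$ is a $k$-isomorphism of varieties \cite[Proposition 9.3]{Bor}. Lemma \ref{L-Poly}, applied to $E$ and to $\varphi^{-1}$, shows that $U^+(m\cO)\subset\varphi(E)$ for some $m$. Thus $\rho(U^+(m\cO))$ is a relatively compact subgroup, which means that $\Lambda\cap U^+(m\cO)$ has finite index in $U^+(m\cO)$.
\end{proof}

Our aim is to show that $\Lambda$ contains an arithmetic subgroup. The intersection $\Lambda\cap\Gamma\cap G(\cO)$ is commensurated by $\Gamma$, and it satisfies the conclusion of Proposition \ref{P-Unip}. So we may, and do, assume that
\[
\Lambda\subset\Gamma\cap G(\cO).
\]
Let $H_0$ be the completion of $\Gamma$ along $\Lambda$, and let $H$ be the closure of the diagonal image of $\Gamma$ in $H_0\times G(k_v)$. This is a second countable t.d.l.c.\ group, and we regard $\Gamma$ as a dense subgroup of it. The closure $\Omega$ of $\Lambda$ in $H$ is compact and open, and $\Gamma\cap\Omega=\Lambda$. Let
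\[
\pi\colon H\to G(k_v)
\]
be the second projection.

\begin{lemma}\label{L-Open}
Let $H'$ be an open subgroup of $H$.
\begin{enumerate}
\item $\Gamma\cap H'$ contains $U^+(m\cO)$ and $U^-(m\cO)$ for some $m$.
\item $\pi(H')$ is open in $G(k_v)$. Thus $\pi$ is an open map.
\item If $H'$ contains $t^j$ for some $j\ge1$, then $H'$ has finite index in $H$, and $\pi(H')=G(k_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $H'\cap\Lambda$ has finite index in $\Lambda$. Now use Proposition \ref{P-Unip} and Lemma \ref{L-Poly}(2).

(2) We may assume that $H'$ is compact. Then $\pi(H')$ is a closed subgroup of $G(k_v)$, hence a Lie subgroup over $\Q_p$, where $p$ is the prime below $v$. By (1) and strong approximation, it contains open subgroups of $U^\pm(k_v)$. So its Lie algebra contains the $k_v$-spaces $\operatorname{Lie}U^\pm(k_v)$. The span of their iterated brackets is a $k_v$-subalgebra normalized by $\operatorname{Lie}L(k_v)$. It is therefore a nonzero ideal, and so it is all of $\operatorname{Lie}G(k_v)$.

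(3) Take $m$ as in (1), and let $u\in U^\pm(m\cO_S)$. The conjugates $t^{jn}ut^{-jn}$ lie in $U^\pm(m\cO_S)$ and tend to $1$ in $G(k_v)$ as $n\to\pm\infty$. So they eventually lie in $U^\pm(m\cO)$. It follows that $\Gamma\cap H'$ contains both groups $U^\pm(m\cO_S)$. By Theorem \ref{T-Global}(2), $\Gamma\cap H'$ has finite index in $\Gamma$, and by density $H'$ has finite index in $H$. Finally, $\pi(H')$ is open and contains $t^j$, so it is noncompact. It equals $G(k_v)$ by Theorem \ref{T-Local}(2).
\end{proof}

Let $A=k_v\times\prod_{w\notin S}\cO_w$. This locally compact ring is the closure of $\cO_S$ in $\A_f$. The next proposition extends the unipotent subgroups of $\Gamma$ to $A$ and splits off the factor $k_v$.

\begin{proposition}\label{P-Extend}
For each sign, there are a continuous homomorphism $\sigma^\pm\colon U^\pm(k_v)\to H$ and a compact subgroup $M^\pm\subset H$ such that:
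\begin{enumerate}
\item $M^\pm$ centralizes the image of $\sigma^\pm$;
\item $t\,\sigma^\pm(u)\,t^{-1}=\sigma^\pm(tut^{-1})$ for all $u\in U^\pm(k_v)$;
\item every $u\in\Gamma\cap U^\pm(k)$, viewed as an element of $H$, lies in $\sigma^\pm(u)M^\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $U=U^\pm$, and let $\overline U$ be the closure of $\Gamma\cap U(k)$ in $U(A)$. By Lemma \ref{L-Poly}(2) and strong approximation, $\overline U$ contains $U(k_v)\times\prod_{w\notin S}U(m\cO_w)$ for some $m$. Hence $\overline U=U(k_v)\times Q$, where $Q$ is a compact subgroup of $\prod_{w\notin S}U(\cO_w)$.

The groups $\Gamma\cap U(m\cO)$ form a base of neighborhoods of $1$ for the topology that $U(A)$ induces on $\Gamma\cap U(k)$. By Lemma \ref{L-Open}(1), the inclusion $\Gamma\cap U(k)\to H$ is continuous for this topology. Since $H$ is locally compact, hence complete, the inclusion extends to a continuous homomorphism $\psi\colon\overline U\to H$. By density, $\psi$ commutes with conjugation by $t$. Take $\sigma^\pm$ to be the restriction of $\psi$ to $U(k_v)$, and put $M^\pm=\psi(Q)$.
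\end{proof}

\section{Compactness of the kernel and conclusion of the proof}\label{S-Kernel}

We keep the notation of \S\ref{S-Ring} and put $C=\ker\pi$. By Lemma \ref{L-Open}, we have an extension of topological groups
\[
1\longrightarrow C\longrightarrow H\stackrel{\pi}{\longrightarrow}G(k_v)\longrightarrow1 .
\]
The main step is the following.

\begin{proposition}\label{P-Bounded}
For every $c\in C$, the set $\{t^nct^{-n}:n\in\Z\}$ is relatively compact.
\end{proposition}

\begin{proof}
Let $B$ be the set of elements of $H$ whose orbit under conjugation by $\langle t\rangle$ is relatively compact. It is closed by Theorem \ref{T-Willis}(2).

Let $\gamma\in\Gamma$ lie in the big cell, and write $\gamma=xly$ with $x\in U^-(k)$, $l\in L(k)$ and $y\in U^+(k)$. These three factors need not lie in $\Gamma$, but the element
\[
\gamma^\flat=\sigma^-(x)^{-1}\,\gamma\,\sigma^+(y)^{-1}
\]
of $H$ is well defined. We claim that $\gamma^\flat\in B$.

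For $n\in\Z$, put
\[
a_n=t^nxt^{-n}x^{-1}\in U^-(k),\qquad b_n=y^{-1}t^nyt^{-n}\in U^+(k).
\]
Since $t$ commutes with $l$, we have
\begin{equation}\label{E-Serre}
t^n\gamma t^{-n}=a_n\,\gamma\,b_n
\end{equation}
in $G(k)$. The elements $a_n$ and $b_n$ are the values at $z=\varepsilon^n$ of the $k$-morphisms
\[
z\mapsto\chi(z)x\chi(z)^{-1}x^{-1}\qquad\text{and}\qquad z\mapsto y^{-1}\chi(z)y\chi(z)^{-1},
\]
both of which send $1$ to $1$. The unit $\varepsilon$ has finite order modulo each ideal $m'\cO_S$. So Lemma \ref{L-Poly} gives an integer $r\ge1$, depending on $\gamma$, such that $a_n,b_n\in\Gamma$ for all $n\in r\Z$. For these $n$, equation (\ref{E-Serre}) is an identity in $\Gamma$, and hence in $H$.

By Proposition \ref{P-Extend}, for $n\in r\Z$ there are $\mu_n^\pm\in M^\pm$ with
\[
a_n=\bigl(t^n\sigma^-(x)t^{-n}\bigr)\,\mu_n^-\,\sigma^-(x)^{-1},\qquad
b_n=\sigma^+(y)^{-1}\,\mu_n^+\,\bigl(t^n\sigma^+(y)t^{-n}\bigr).
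\]
Substituting these expressions in (\ref{E-Serre}), we obtain
\[
t^n\gamma^\flat t^{-n}
=\bigl(t^n\sigma^-(x)t^{-n}\bigr)^{-1}a_n\,\gamma\,b_n\bigl(t^n\sigma^+(y)t^{-n}\bigr)^{-1}
=\mu_n^-\,\gamma^\flat\,\mu_n^+ .
\]
Thus the orbit of $\gamma^\flat$ under $\langle t^r\rangle$ lies in the compact set $M^-\gamma^\flat M^+$. Its orbit under $\langle t\rangle$ lies in a union of $r$ conjugates of this set, which proves the claim.

Now let $c\in C$, and choose $\gamma_i\in\Gamma$ converging to $c$ in $H$. Then $\gamma_i\to1$ in $G(k_v)$. So for large $i$ we can write $\gamma_i=x_il_iy_i$ as above, with $x_i\to1$ in $U^-(k_v)$ and $y_i\to1$ in $U^+(k_v)$. By the continuity of $\sigma^\pm$, the elements $\gamma_i^\flat\in B$ converge to $c$. Since $B$ is closed, $c\in B$.
\end{proof}

\begin{lemma}\label{L-CompGen}
The group $C$ is compactly generated.
\end{lemma}

\begin{proof}
The open subgroup $\pi^{-1}(G(\cO_v))$ of $H$ meets $\Gamma$ in $\Gamma\cap G(\cO)$. It is therefore generated by $\Omega$ and the finitely generated group $\Gamma\cap G(\cO)$. The group $C$ is a closed cocompact subgroup of this compactly generated group, so it is compactly generated too.
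\end{proof}

\begin{theorem}\label{T-Compact}
The group $C$ is compact. Consequently, $\Lambda$ has finite index in $G(\cO)$.
\end{theorem}

\begin{proof}
By Proposition \ref{P-Bounded} and Lemma \ref{L-Stable}(2), $t$ normalizes a compact open subgroup $W$ of $C$. The normalizer $H_1$ of $W$ in $H$ is open, because $H$ acts continuously on $C$ and $W$ is compact and open in $C$. It contains $t$, so it has finite index by Lemma \ref{L-Open}(3). The group
\[
D=(C\cap H_1)/W
\]
is a discrete normal subgroup of $H_1/W$, and it is finitely generated by Lemma \ref{L-CompGen}. It suffices to show that $D$ is finite.

Let $d\in D$. Its centralizer in $H_1/W$ is open, since $D$ is discrete and normal. Its orbit under $\langle t\rangle$ is finite by Proposition \ref{P-Bounded}, so the centralizer contains a positive power of $t$. Apply this to a finite generating set of $D$. We find that the preimage $H_2\subset H_1$ of the centralizer of $D$ is open and contains a positive power of $t$. By Lemma \ref{L-Open}(3), $H_2$ has finite index in $H$, and we obtain a central extension
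\[
1\longrightarrow D_2\longrightarrow H_2/W\longrightarrow G(k_v)\longrightarrow1 .
\]
Here $D_2=D\cap(H_2/W)$ has finite index in $D$, so it is a finitely generated abelian group.

Suppose that $D_2$ is infinite. Then there is a nonzero homomorphism $\phi\colon D_2\to\R$. The map $H_2/W\to G(k_v)$ is a local isomorphism of t.d.l.c.\ groups, so it has a continuous set-theoretic section $s$ with $s(1)=1$. By Theorem \ref{T-Local}(4), there is a continuous function $f\colon G(k_v)\to\R$ with
\[
\phi\bigl(s(g)s(h)s(gh)^{-1}\bigr)=f(g)+f(h)-f(gh)\qquad\text{for all }g,h\in G(k_v).
\]
Then $d\,s(g)\mapsto\phi(d)+f(g)$ is a continuous homomorphism $H_2/W\to\R$ that extends $\phi$. But $\Gamma\cap H_2$ is dense in $H_2$, and it has finite abelianization by Theorem \ref{T-Global}(1). So this homomorphism vanishes, which is a contradiction. Hence $D$ is finite and $C$ is compact.

It follows that $\pi^{-1}(G(\cO_v))$ is compact, so its open subgroup $\Omega$ has finite index. Intersecting with $\Gamma$, we see that $\Lambda$ has finite index in $\Gamma\cap G(\cO)$, and hence in $G(\cO)$.
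\end{proof}

We now prove the statements of \S\ref{S-Intro}.

\begin{proof}[Proof of Theorem \ref{T-Main}]
If $S=V_\infty$, put $S_1=S$. Otherwise, choose a finite place $v\in S$ and put $S_1=V_\infty\cup\{v\}$. Since $G$ is isotropic over $k$, each place contributes at least $1$ to the rank, so $\rk_{S_1}G\ge2$ in both cases. The group $\Gamma\cap G(\cO_{S_1})$ has finite index in $G(\cO_{S_1})$ and commensurates $\Lambda$. By Proposition \ref{P-Arch} in the first case, and by Theorem \ref{T-Compact} in the second, $\Lambda$ contains an arithmetic subgroup.

By Lemma \ref{L-Over}, $\Lambda$ is $S'$-arithmetic, where $S'$ consists of $V_\infty$ and the finite places at which $\Lambda$ is unbounded. If $\Lambda\subset\Gamma$, all these places lie in $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-Hom}]
Let $W$ be a compact open subgroup of $H$. It is infinite, because $H$ is not discrete. The group $\Lambda=\rho^{-1}(W)$ has dense image in $W$, so it is infinite, and it is commensurated by $\Gamma$. By Theorem \ref{T-Main}, it is $S'$-arithmetic for some $S'\subset S$.

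Put $T=S\setminus S'$ and $W'=\prod_{v\in T}G(\cO_v)$. The preimage $\Lambda'$ of $W'$ in $\Gamma$ is also $S'$-arithmetic, so it is commensurable with $\Lambda$. Let $\widetilde H$ be the closure of the diagonal image of $\Gamma$ in $H\times G_T$. Its open subgroups $\widetilde H\cap(W\times G_T)$ and $\widetilde H\cap(H\times W')$ are the closures of $\Lambda$ and $\Lambda'$, respectively. Both are compact, by commensurability. So the two projections
\[
p_1\colon\widetilde H\to H,\qquad p_2\colon\widetilde H\to G_T
\]
are proper, and in particular closed. The map $p_1$ has dense image, so it is onto. By strong approximation, the image of $p_2$ has finite index in $G_T$. By Theorem \ref{T-Local}(2), $p_2$ is therefore onto, and the compact normal subgroup $p_2(\ker p_1)$ of $G_T$ is central. Thus $p_2$ induces a continuous surjection $\theta\colon H\to G_T/Z(G_T)$. Its kernel $p_1(p_2^{-1}(Z(G_T)))$ is compact, and $\theta\circ\rho$ is the natural map.
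\end{proof}

\begin{proof}[Proof of Corollary \ref{C-GS}]
Let $\mathcal C$ be the commensurator of $\Lambda$ in $G(k_\infty)$, and put $\Delta=\mathcal C\cap G(k)$. Since $\Delta\supset\Gamma_0$, Lemma \ref{L-Over} shows that $\Delta$ is $S$-arithmetic for some $S$. If $S\ne V_\infty$, then $\rk_SG\ge2$, and by Theorem \ref{T-Main} the group $\Lambda$ contains an arithmetic subgroup. This contradicts $[\Gamma_0:\Lambda]=\infty$. So $\Delta$ is arithmetic, and hence discrete in $G(k_\infty)$.

As at the start of \S\ref{S-Ring}, $\Lambda$ is Zariski-dense. For $g\in\mathcal C$, conjugation by $g$ maps the Zariski-dense subset $\Lambda\cap g^{-1}\Lambda g$ of $G(k)$ into $G(k)$, so it is defined over $k$. Therefore $\mathcal C$ normalizes $G(k)$, and hence $\Delta$. The normalizer of $\Delta$ is a closed subgroup of the Lie group $G(k_\infty)$. Its identity component centralizes the discrete Zariski-dense group $\Delta$, so it is trivial. Thus the normalizer is discrete, and so is $\mathcal C$.
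\end{proof}

\end{document}
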